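\documentclass{amsart}
\usepackage{amssymb, mathrsfs}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\Xd}{X^{\mathrm{div}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\ord}{ord}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\ft}{\mathfrak{t}}

\title{Extremal metrics and filtrations}
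\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a polarized manifold admits an extremal K\"ahler metric if and only if it is relatively K-stable with respect to rational filtrations of its homogeneous coordinate ring. No uniformity is assumed. This establishes, for rational weights, the form of the Yau-Tian-Donaldson conjecture proposed by Sz\'ekelyhidi.
\end{abstract}
\maketitle

\section{Introduction}
Which polarized manifolds $(X,L)$ carry an extremal metric, in the sense of Calabi~\cite{Cal}, in the class $c_1(L)$? Many examples are known on blowups, in points by Arezzo-Pacard~\cite{AP} and Arezzo-Pacard-Singer~\cite{APS}, and along submanifolds by Seyyedali-Sz\'ekelyhidi~\cite{SS} (see also \cite{BJT}). The general answer predicted by the Yau-Tian-Donaldson conjecture~\cite{Tian, Don02, Sz07} was that the relative Futaki invariant should be positive on all non-trivial test-configurations. The examples of \cite{ACGT} suggested that this is too weak, since a limit of test-configurations may destabilize when no single one does, and a counterexample has now been given by Liu~\cite{Liu}.

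Sz\'ekelyhidi~\cite{Sz15} proposed to correct the conjecture by admitting such limits, in the form of filtrations of the homogeneous coordinate ring. Using blowups, he proved that a constant scalar curvature K\"ahler (cscK) manifold with finite automorphism group is stable in this stronger sense. In this paper we prove the converse, allowing rational weights, and we obtain both implications for extremal metrics with arbitrary automorphism group.

To state the result, let $R_k=H^0(X,L^k)$ and $N_k=\dim R_k$. A \emph{filtration} of $R_k$ is a function $\eta:R_k\setminus\{0\}\to\mathbf{R}$ such that each set $\{\eta\geq a\}\cup\{0\}$ is a subspace. There is an \emph{adapted} basis $\sigma_i$, such that each of these subspaces is spanned by basis vectors. The numbers $\lambda_i=\eta(\sigma_i)$ are the \emph{weights}, and we put $\overline\eta=(kN_k)^{-1}\sum\lambda_i$. We call $\eta$ rational, or integral, if its weights are. For large $k$, a rational $\eta$ defines a test-configuration once denominators are cleared. It generates filtrations $\eta_m$ of $R_{mk}$, and we define $E(\eta)$, the Futaki invariant and the Chow weight by
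\[ \overline{\eta_m}=E(\eta)-\frac{\Fut(\eta)}{2mk}+O(m^{-2}),\qquad \Chow(\eta)=2k\big(E(\eta)-\overline\eta\big). \]
We also write $M(\eta)$ for the non-Archimedean Mabuchi functional of \cite{BHJ1}. This is the Futaki invariant of a normalized base change with reduced central fiber, divided by the degree of the base change.

A filtration $\chi$ of the ring $\bigoplus R_k$ consists of filtrations $\chi^{(k)}$ of all the $R_k$, such that
\[ \chi(\sigma\sigma')\geq\chi(\sigma)+\chi(\sigma'),\qquad |\chi^{(k)}|\leq\Lambda k \]
for some constant $\Lambda$. Fix a maximal compact torus $T$ in the group of automorphisms of $X$ that lift to $L$, together with a lift of its action. Let $\xi_{\ext}\in\ft=\mathrm{Lie}(T)$ be the extremal vector field, normalized as in Section~\ref{sec:energy}. If $\chi$ is $T$-invariant, we take adapted bases consisting of eigenvectors of $T$, with eigenvalues $\alpha_i\in\ft^*$. For $\xi\in\ft$ let $\chi+\xi$ be the filtration with weights $\lambda_i+\alpha_i(\xi)$. By Boucksom-Chen~\cite{BC} the distribution of these weights, divided by $k$, converges as $k\to\infty$. We write $\|\chi+\xi\|$ for the standard deviation of the limit. By polarization, the covariance $\cov(\chi^{(k)},\xi)$ of the numbers $\lambda_i/k$ and $\alpha_i(\xi)/k$ also has a limit $\langle\chi,\xi\rangle$. We set
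\[ \|\chi\|_T=\min_{\xi\in\ft}\|\chi+\xi\|,\qquad
\Fut_T(\chi)=\liminf_{k\to\infty}\Fut(\chi^{(k)})+\langle\chi,\xi_{\ext}\rangle, \]
and define $\Chow_T(\chi)$ and $M_T(\chi)$ in the same way as $\Fut_T(\chi)$.

\begin{thm}\label{thm:main}
For a polarized manifold $(X,L)$ the following are equivalent.
\begin{itemize}
\item[(a)] The class $c_1(L)$ contains an extremal metric.
\item[(b)] $\Fut_T(\chi)>0$ for all $T$-invariant rational filtrations with $\|\chi\|_T>0$.
\item[(c)] $\Chow_T(\chi)>0$ for all $T$-invariant rational filtrations with $\|\chi\|_T>0$.
\item[(d)] $M_T(\chi)>0$ for all $T$-invariant integral filtrations with $\|\chi\|_T>0$.
\end{itemize}
\end{thm}

The filtrations in \cite{Sz15} are integral, and are indexed with the opposite sign. Allowing rational weights amounts to allowing a base change in each test-configuration $\chi^{(k)}$, and in (d) this base change is built into the invariant instead. Our proof needs one or the other, since rounding the weights changes the Chow weight by an amount that need not be small. We do not claim that integral filtrations suffice in (b) and (c).

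Chen-Cheng~\cite{CC1,CC2} and He~\cite{He} reduced the existence problem to coercivity of the K-energy. Building on this and on work of Li~\cite{Li22}, Boucksom-Jonsson~\cite{BJ} characterized existence by stability with respect to all non-Archimedean metrics of finite energy. Darvas-Zhang~\cite{DZ} found a further criterion, and Trusiani~\cite{Tr} proved that uniform K-stability is sufficient. These criteria either require a uniform inequality, or test objects which may be unbounded. They therefore do not produce a destabilizing filtration on a manifold which is K-stable but not uniformly so, and this is the case that Theorem~\ref{thm:main} settles.

In the setting of \cite{Sz15} we obtain the following.

\begin{cor}
Suppose that $(X,L)$ has finite automorphism group. Then $c_1(L)$ contains a cscK metric if and only if $\liminf_k\Fut(\chi^{(k)})>0$ for all rational filtrations with $\|\chi\|>0$.
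\end{cor}
\begin{proof}
The torus is trivial, and every extremal metric is cscK.
\end{proof}

For toric manifolds the result says that Donaldson's functional~\cite{Don02} only has to be tested on convex functions that are continuous up to the boundary.

\begin{cor}
Let $(X,L)$ be toric, with polytope $P$ and lattice measure $d\sigma$ on $\partial P$. Let $s_P$ be the affine function for which $\mathscr{L}(g)=\int_{\partial P}g\,d\sigma-\int_Ps_Pg\,dx$ vanishes on affine functions. Then $c_1(L)$ contains an extremal metric if and only if $\mathscr{L}(g)>0$ for all non-affine continuous convex functions $g$ on the closed polytope.
\end{cor}
\begin{proof}
Necessity is known~\cite{CLS}. If there is no extremal metric, we apply Proposition~\ref{prop:key} below. The filtration associated to $\psi_i$ gives the monomial $z^\alpha\in R_k$ the weight $-kg_i(\alpha/k)$, with $g_i$ convex and piecewise linear, and $M_T(\psi_i)=\mathscr{L}(g_i)/\mathrm{Vol}(P)$ by the computation in \cite{Don02}. The $g_i$ converge uniformly to some $g$ with $\mathscr{L}(g)\leq0$, and $g$ is not affine since $\|\chi_f\|_T>0$.
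\end{proof}

The paper is organized as follows. In Section~\ref{sec:problem} we state our main approximation result, and deduce from it that stability implies existence. In Section~\ref{sec:limit} we prove an estimate along the continuity path which is linear in the entropy, and use it to construct a uniformly convergent sequence of test-configurations. In Section~\ref{sec:entropy} we modify this sequence in order to control its Futaki invariants. Section~\ref{sec:necessity} shows that existence implies stability.

\section{The approximation problem}\label{sec:problem}

\subsection{Energy functionals}\label{sec:energy}
Let $n=\dim X$, $V=L^n$ and $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$. Fix a $T$-invariant metric $h$ on $L$ with K\"ahler curvature form $\omega$. Pointwise norms of sections are taken using $h$, and $\|\cdot\|_\infty$ is the supremum norm. For an $\omega$-psh function $u$ we write $\omega_u=\omega+dd^cu$ and $\MA(u)=V^{-1}\omega_u^n$, and we put $\mu=\MA(0)$. The scalar curvature is $S(\omega_u)=\tr_u\Ric(\omega_u)$, with average $\underline S$. The Monge-Amp\`ere energy is defined by $\cE(0)=0$ and $d\cE_u(\dot u)=\int\dot u\,\MA(u)$. It is concave, so $\cE(v)-\cE(u)\leq\int(v-u)\MA(u)$. We put
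\[ \cJ(u)=\cE(u)-\int u\,\MA(u),\qquad \Ent(u)=\int\log\frac{\MA(u)}{\mu}\,\MA(u). \]

For $\xi\in\ft$ let $g_\xi\in T^{\mathbf C}$ multiply sections with eigenvalue $\alpha$ by $e^{\alpha(\xi)/2}$. Write $g_\xi^*(he^{-u})=he^{-u'}$ and $\xi\star u=u'-c_\xi$, where the constant $c_\xi$, linear in $\xi$, is such that $\cE(\xi\star u)=\cE(u)$. Then $\xi\star u-\xi\star v=g_\xi^*(u-v)$, and for eigenvectors $\sigma_i\in R_k$ we have
\begin{equation}\label{eq:star}
\xi\star\Big(\frac1k\log\sum|\sigma_i|^2\Big)=\frac1k\log\sum e^{\alpha_i(\xi)}|\sigma_i|^2-c_\xi .
\end{equation}
If $u$ is a smooth invariant K\"ahler potential, then $\theta_\xi(u)=\frac{d}{ds}\big|_{s=0}(s\xi\star u)$ is a Hamiltonian with mean zero, and it is bounded independently of $u$. The $L^2$-projection of $S(\omega_u)-\underline S$ to the space of these Hamiltonians is $\theta_{\ext}(u)=\theta_{\xi_{\ext}}(u)$, with $\xi_{\ext}$ independent of $u$. The class $c_1(L)$ contains an extremal metric if and only if $S(\omega_u)-\underline S=\theta_{\ext}(u)$ for some invariant $u$ (see \cite{SzBook}).

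The relative K-energy of an invariant potential is $\cM=\Ent+\cG$, where
\[ \cG(0)=0,\qquad d\cG_u(\dot u)=\int\dot u\,\big(\underline S+\theta_{\ext}(u)-\tr_u\Ric(\omega)\big)\MA(u). \]
It satisfies $\cM(\xi\star u)=\cM(u)$. Integrating along line segments shows that $\cE$ and $\cG$ are Lipschitz for the supremum norm, so that they extend to continuous potentials. The same computation, with the standard comparison between Aubin's functionals, gives
\begin{equation}\label{eq:GJ}
|\cG(u)|\leq C(1+\cJ(u)),\qquad 0\leq\cJ(u)\leq\osc u .
\end{equation}
By Berman-Berndtsson~\cite{BB}, $\cM$ is convex along the weak geodesic joining two smooth invariant K\"ahler potentials.

We will use the continuity path
\begin{equation}\label{eq:path}
S(\omega_\phi)-\underline S-\theta_{\ext}(\phi)=t(\tr_\phi\omega-n),\qquad t\geq0,
\end{equation}
for smooth invariant $\phi$, and the following facts about it \cite{CC1,CC2,Ha,He,DJL}. There is a solution for all large $t$, and solvability is an open condition for $t>0$. Solutions minimize $\cM+t\cJ$ among invariant potentials. Solutions with $\sup\phi=0$, for which $t$ and $\Ent(\phi)$ are bounded, form a compact set of K\"ahler potentials in $C^\infty$.

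\subsection{Test-configurations as functions}
We use the language of Boucksom-Hisamoto-Jonsson~\cite{BHJ1,BHJ2}. Let $\Xd$ be the set of valuations $c\ord_F$, where $F$ is a prime divisor over $X$ and $c\geq0$ is rational, and let $A:\Xd\to\mathbf{Q}_{\geq0}$ be the log discrepancy. Given sections $\sigma_i\in R_k$ without common zeros, and rational numbers $\lambda_i$, set
\begin{equation}\label{eq:FS}
\psi(v)=\frac1k\max_i\big(\lambda_i-v(\sigma_i)\big),\qquad w_s=\frac1k\log\sum_ie^{\lambda_is}|\sigma_i|^2\quad(s\geq0).
\end{equation}
We let $\sH$ be the set of all such functions $\psi$ on $\Xd$, and we say that $w_s$ is a ray \emph{attached} to $\psi$. We call $\psi$ invariant if the $\sigma_i$ can be taken to be eigenvectors of $T$, and we then use such sections to form $w_s$. If the $\sigma_i,\lambda_i$ are an adapted basis and the weights of $\eta$, we write $\psi=\FS(\eta)$. In the other direction, any bounded function $f$ on $\Xd$ defines a filtration of the ring by
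\[ \chi_f(\sigma)=\inf_v\big(kf(v)+v(\sigma)\big),\qquad\sigma\in R_k, \]
and we have $|\chi_f-\chi_{f'}|\leq k\|f-f'\|_\infty$ on $R_k$.

By a \emph{model} we mean a projective manifold $\cX$ with a $\mathbf{C}^*$-equivariant birational morphism to $X\times\mathbf{P}^1$, which is an isomorphism away from the fiber $\cX_0=\sum b_aE_a$ over $0$, such that $\cX_0$ has simple normal crossing support. We omit pullbacks from the notation. The valuation $b_a^{-1}\ord_{E_a}$ restricts to some $v_a\in\Xd$, and every element of $\Xd$ arises in this way. A $\mathbf{Q}$-divisor $D$ supported in $\cX_0$ defines a bounded function $f_D$ on $\Xd$ by $f_D(v_a)=b_a^{-1}\ord_{E_a}D$, where we pass to higher models as needed. Then $\sH$ consists of the $f_D$ for which $\cL=L+D$ is semiample over $\mathbf{P}^1$, and the invariant elements are those defined on $T^{\mathbf C}$-equivariant models. We have
\[ K^{\log}_{\cX}:=K_{\cX/X\times\mathbf{P}^1}+\cX_{0,\mathrm{red}}-\cX_0=\sum_a b_aA(v_a)E_a, \]
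and the function defined by $K^{\log}_\cX$ lies between $0$ and $A$. For $\psi=f_D\in\sH$ put
\begin{gather*}
\MA(\psi)=\frac1V\sum_ab_a(E_a\cdot\cL^n)\,\delta_{v_a},\qquad E(\psi)=\frac{\cL^{n+1}}{(n+1)V},\\
H(\psi)=\int A\,\MA(\psi)=\frac{K_\cX^{\log}\cdot\cL^n}{V},\qquad M(\psi)=H(\psi)+\frac{K_X\cdot\cL^n}{V}+\underline S E(\psi).
\end{gather*}
For invariant $\psi$ let $M_T(\psi)=M(\psi)+\langle\chi_\psi,\xi_{\ext}\rangle$, and define $G$ by $M_T=H+G$. Adding a rational constant to $\psi$ does not change $H$, $G$ or $M$. We need the following known facts, of which the first two are from \cite{BHJ1}.

\begin{itemize}
\item[(A)] We have $E(\psi)-E(\psi')\geq\int(\psi-\psi')\MA(\psi)$. If $\psi=\FS(\eta)$, then $E(\eta)=E(\psi)$ and $\Fut(\eta)\geq M(\eta)=M(\psi)$.

\item[(B)] For $\psi\in\sH$, the infimum defining $\chi_\psi$ is attained on the finite support of $\MA(\psi)$, and $\lim_k\overline{\chi_\psi^{(k)}}=E(\psi)$. For sufficiently divisible $k$ we have
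\[ \FS(\chi_\psi^{(k)})=\FS(\lfloor\chi_\psi^{(k)}\rfloor)=\psi,\qquad\Fut(\chi_\psi^{(k)})=M(\psi), \]
and $\Chow(\chi_\psi^{(k)})\to M(\psi)$ along such $k$. Indeed, a multiple of $\chi_\psi$ is the filtration of a normal test-configuration with reduced central fiber. In particular, for any $\psi'\in\sH$ the supremum of $\psi'-\psi$ is attained on the support of $\MA(\psi)$.

\item[(C)] If $w_s,w'_s$ are attached to $\psi,\psi'$, then $\sup(w_s-w_s')=s\sup(\psi-\psi')+O(1)$. As $s\to\infty$ we have $s^{-1}\cE(w_s)\to E(\psi)$, and for invariant $\psi$ also $s^{-1}\cG(w_s)\to G(\psi)$. See \cite{BHJ2}, and \cite{Der} for the term involving $\xi_{\ext}$. It follows that $G$ is Lipschitz for the supremum norm.

\item[(D)] If $\psi\leq\psi'+\delta A+\epsilon$ with $\delta>0$, then
\[ \delta\log\int e^{(w_s-w_s')/\delta}\,d\mu\leq\epsilon s+O(\log s). \]
Indeed, on a common model we have $D-D'\leq\delta K_\cX^{\log}+\epsilon\cX_0$. On the fiber over a point $\tau$ with $|\tau|^2=e^{-s}$, the measure being integrated is therefore at most $Ce^{\epsilon s/\delta}$ times the volume form induced by a smooth metric on $K_\cX+\cX_{0,\mathrm{red}}$. The latter has mass $O(s^n)$ by \cite[Lemma 3.11]{BHJ2}.
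\end{itemize}

\subsection{The approximation result}
The main work will be to prove the following.

\begin{prop}\label{prop:key}
Suppose that $c_1(L)$ contains no extremal metric. Then there are invariant $\psi_i\in\sH$, converging uniformly on $\Xd$ to a function $f$, such that
\[ \|\chi_f\|_T>0,\qquad\limsup_{i\to\infty}M_T(\psi_i)\leq0. \]
\end{prop}

Uniform convergence is what allows us to assemble the $\psi_i$ into one filtration.

\begin{proof}[Proof that each of (b), (c), (d) implies (a)]
Suppose that (a) fails. Passing to a subsequence in Proposition~\ref{prop:key}, we can assume that $\|\psi_i-f\|_\infty\leq2^{-i}$. After subtracting $3\cdot2^{-i}$ from $\psi_i$, the sequence is increasing. Choose $k_1<k_2<\dots$ so divisible that (B) applies to $\psi_i$ in degree $k_i$, with
\[ |\Chow(\chi_{\psi_i}^{(k_i)})-M(\psi_i)|\leq 1/i. \]
Define $\chi=\chi_{\psi_i}$ on $R_k$ for $k_i\leq k<k_{i+1}$, and $\chi=\chi_{\psi_1}$ in degrees below $k_1$. Since each $\chi_{\psi_i}$ is multiplicative, and these filtrations increase with $i$, we see that $\chi$ is an invariant rational filtration of the ring. Similarly $\lfloor\chi\rfloor$ is an invariant integral filtration.

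On $R_k$ both differ from $\chi_f$ by $o(k)$. They therefore have the same norm $\|\cdot\|_T$ as $\chi_f$, which is positive, and their pairing with $\xi_{\ext}$ is $\lim_i\langle\chi_{\psi_i},\xi_{\ext}\rangle$. Looking at the degrees $k_i$, we find that $\Fut_T(\chi)$, $\Chow_T(\chi)$ and $M_T(\lfloor\chi\rfloor)$ are all at most $\limsup M_T(\psi_i)\leq0$.
\end{proof}

\section{A uniform limit of test-configurations}\label{sec:limit}

\subsection{An estimate linear in the entropy}
Chen-Cheng~\cite{CC1} bound the solutions of \eqref{eq:path} in terms of their entropy. We need to know that the bound is linear. We begin with a quantitative form of Ko\l odziej's iteration (see \cite{GZ}). Recall that there is a $\beta>0$ such that
\begin{equation}\label{eq:alpha}
\int e^{-\beta u}\,d\mu\leq C\quad\text{for all $\omega$-psh $u$ with }\sup u=0.
\end{equation}

\begin{lem}\label{lem:iteration}
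There is a constant $C$ with the following property. Let $u,v$ be continuous $\omega$-psh functions, with $\|\MA(u)/\mu\|_{L^2(\mu)}\leq e^b$. If $a\in\mathbf{R}$ and $0<r\leq1$ satisfy
\[ \mu(\{v-u>a\})\leq C^{-1}e^{-4b}\Big(\frac{r}{1+\osc v}\Big)^{4n}, \]
then $v-u\leq a+r$ on $X$. Moreover $\osc u\leq C(1+b)$.
\end{lem}
\begin{proof}
Put $m(a)=\mu(\{v-u>a\})$ and $O=1+\osc v$. Let $0<\tau\leq1$, and let $w$ be $\omega$-psh with $-1\leq w\leq0$. The function $v'=(1-\tau/O)v+(\tau/O)(w+\inf v)$ lies between $v-\tau$ and $v$. The comparison principle on $\{v'-u>a\}$ gives
\[ (\tau/O)^n\MA(w)(\{v-u>a+\tau\})\leq\MA(u)(\{v-u>a\})\leq e^bm(a)^{1/2}. \]
Taking the supremum over $w$, and using the volume-capacity inequality $\mu\leq C\,\mathrm{Cap}^4$, we get
\[ m(a+\tau)\leq C(O/\tau)^{4n}e^{4b}m(a)^2. \]
Apply this successively with $\tau=r/2,r/4,\dots$. Under our hypothesis, induction shows that $m(a+r-2^{-i}r)\leq2^{-4ni}m(a)$. So $m(a+r)=0$, and the first claim follows by continuity. For the second, take $v=\sup u$ and $r=1$. By \eqref{eq:alpha} the hypothesis holds with $a=C(1+b)$.
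\end{proof}

The next proof combines the auxiliary Monge-Amp\`ere equation of Chen-Cheng with pluripotential theory, as was also done by Deruelle and Di Nezza. The use of an envelope follows Guedj-Lu~\cite{GL}.

\begin{prop}\label{prop:linear}
Let $\phi$ be a smooth K\"ahler potential with $\MA(\phi)=e^F\mu$, such that $\Delta_\phi F\geq-K(1+\tr_\phi\omega)$ for some $K\geq1$. Then
\[ \osc\phi+\log\|e^F\|_{L^2(\mu)}\leq C(1+\Ent(\phi)), \]
where $C$ depends only on $(X,\omega)$ and $K$.
\end{prop}
\begin{proof}
Normalize $\sup\phi=0$. Let $b=\int\sqrt{1+F^2}\,\MA(\phi)$, so that $1\leq b\leq\Ent(\phi)+2$. By Yau's theorem there is a smooth K\"ahler potential $v$ with
\[ \MA(v)=b^{-1}\sqrt{1+F^2}\,\MA(\phi),\qquad\sup v=0. \]
Fix $\gamma=\min(1,\beta/2)$ and $a=\gamma/(K+1)\leq1/2$. We first show that
\begin{equation}\label{eq:av}
\phi\geq av-Cb.
\end{equation}

Let $g=(\phi-av)/(1-a)$, and let $p$ be the largest $\omega$-psh function below $g$. Then $p$ is $C^{1,1}$, we have $\omega_g\geq0$ on the contact set $Z=\{p=g\}$, and $\MA(p)=\mathbf{1}_Z\MA(g)$ (see \cite{To}). Since $\omega_\phi=(1-a)\omega_g+a\omega_v$, on $Z$ we have
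\[ \MA(\phi)\geq(1-a)^n\MA(g)+a^n\MA(v). \]
This shows first that $F\leq a^{-n}b$ on $Z$, and then that $\MA(p)\leq e^{Cb}\mathbf{1}_Z\,\mu$. By Lemma~\ref{lem:iteration} we get $\osc p\leq Cb$. In addition $\mu(Z)\geq e^{-Cb}$, so by \eqref{eq:alpha} there is a point of $Z$ at which $\phi\geq-Cb$. At this point $p\geq\phi/(1-a)\geq-Cb$. Hence $g\geq p\geq-Cb$ everywhere, which is \eqref{eq:av}.

Now consider $Q=F+\gamma v-(K+1)\phi$. At a maximum point of $Q$ we have
\[ 0\geq\Delta_\phi Q\geq\gamma\tr_\phi\omega_v-C\geq\gamma n\big(b^{-1}\sqrt{1+F^2}\big)^{1/n}-C, \]
so $F\leq Cb$ at this point. Together with \eqref{eq:av} this gives $Q\leq Cb$ on $X$, and so $F\leq Cb-\gamma v$. From \eqref{eq:alpha} we obtain $\|e^F\|_{L^2}\leq e^{Cb}$, and Lemma~\ref{lem:iteration} gives $\osc\phi\leq Cb$.
\end{proof}

From now until the end of Section~\ref{sec:entropy} we assume that there is no extremal metric in $c_1(L)$. By the facts recalled about \eqref{eq:path}, there is a bounded sequence $t_j>0$ with solutions $\phi_j$ such that $\sup\phi_j=0$ and $\Ent(\phi_j)\to\infty$. Since $\phi_j$ minimizes $\cM+t_j\cJ$, we have
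\[ \cM(\phi_j)\leq0,\qquad\cJ(\xi\star\phi_j)\geq\cJ(\phi_j)\quad\text{for all }\xi\in\ft. \]
Write $\MA(\phi_j)=e^{F_j}\mu$ and $\ell_j=\osc\phi_j$. We have $\Delta_{\phi_j}F_j=\tr_{\phi_j}\Ric(\omega)-S(\omega_{\phi_j})$, so Proposition~\ref{prop:linear} applies with a fixed $K$. Using also \eqref{eq:GJ}, we get
\[ C^{-1}\ell_j-1\leq\Ent(\phi_j)\leq-\cG(\phi_j)\leq C(1+\cJ(\phi_j))\leq C(1+\ell_j). \]
Thus $\ell_j\to\infty$, and there is a $c>0$ such that for large $j$
\begin{equation}\label{eq:seq}
\|e^{F_j}\|_{L^2}\leq e^{C\ell_j},\qquad\osc(\xi\star\phi_j)\geq c\,\ell_j\quad\text{for all }\xi\in\ft.
\end{equation}
Let $u^j_s$, for $0\leq s\leq\ell_j$, be the weak geodesic from $0$ to $\phi_j$. It is continuous, invariant and non-positive, and by convexity
\begin{equation}\label{eq:Mneg}
\cM(u^j_s)\leq0.
\end{equation}

\subsection{Bergman rays}
We next approximate these geodesics by Bergman geodesics, in the manner of Phong-Sturm and Berndtsson. The first bound in \eqref{eq:seq} makes the error uniform in $j$. Below, $C$ is independent of $j,k,s$, while $C_k$ may depend on $k$.

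\begin{prop}\label{prop:rays}
After passing to a subsequence in $j$, for each large $k$ there is a basis of eigenvectors $\sigma_i\in R_k$, and there are $\lambda_i\in\mathbf{Q}$, such that the function $f_k\in\sH$ and the ray $w^k_s$ defined by \eqref{eq:FS} satisfy the following.
\begin{enumerate}
\item For each $s\geq0$ we have $\limsup_j\|u^j_s-w^k_s\|_\infty\leq Cs/k+C_k$.
\item For each $\xi\in\ft$, two of the numbers $k^{-1}\big(\chi_{f_k}(\sigma_i)+\alpha_i(\xi)\big)$ differ by at least $c-C/k$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a large $k_0$, with $k_0\omega+\Ric(\omega)\geq\omega$. For $k>k_0$ define a Hermitian form on $R_k$ by
\[ \Hilb(u)(\sigma)=\int|\sigma|^2e^{-(k-k_0)u}\,d\mu. \]
For any positive Hermitian form $N$ write $\FS(N)=k^{-1}\log\sum|e_i|^2$, where the $e_i$ are $N$-orthonormal. This is decreasing in $N$. If $k_0$ is large enough, the Ohsawa-Takegoshi theorem gives
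\begin{equation}\label{eq:OT}
\FS(\Hilb(u))\geq(1-k_0/k)u-C/k\geq u-C/k
\end{equation}
for all continuous $\omega$-psh functions $u\leq0$ (see \cite{DLR}).

We drop the index $j$ for the moment. Choose a $\Hilb(0)$-orthonormal basis of eigenvectors $\sigma_i$ which is orthogonal for $\Hilb(\phi)$, and write $\Hilb(\phi)(\sigma_i)=e^{-\lambda_i\ell}$. Since $-\ell\leq\phi\leq0$, we have $-k\leq\lambda_i\leq0$. Let $N_s$ be the diagonal form with $N_s(\sigma_i)=e^{-\lambda_is}$, and let $w_s=\FS(N_s)$. The weight $he^{-u_s}$ is psh jointly in space and time, so by our choice of $k_0$ Berndtsson's positivity theorem~\cite{Bo} applies to $\Hilb(u_s)$. The resulting maximum principle (see \cite{DLR}) states that
\begin{equation}\label{eq:Bo}
N_s\leq\Hilb(u_s)\quad\text{for }0\leq s\leq\ell.
\end{equation}
With \eqref{eq:OT} this gives $w_s\geq u_s-C/k$.

For an upper bound, note that $\osc w_\ell\leq\ell+C_k$, and that
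\[ \int e^{k(w_\ell-\phi)}\,d\mu\leq e^{k_0\ell}\sum_ie^{\lambda_i\ell}\,\Hilb(\phi)(\sigma_i)=e^{k_0\ell}\dim R_k. \]
By Chebyshev's inequality and \eqref{eq:seq}, we can apply Lemma~\ref{lem:iteration} to $u=\phi$ and $v=w_\ell$, with $r=1/k$ and $a=C\ell/k+C_k$. So $w_\ell\leq\phi+C\ell/k+C_k$. It follows that $w_s-Cs/k-C_k$ is a subgeodesic lying below $u_s$ at both endpoints, and hence everywhere. Thus
\begin{equation}\label{eq:close}
\|u_s-w_s\|_\infty\leq Cs/k+C_k\quad\text{for }0\leq s\leq\ell.
\end{equation}

We record two consequences. First, \eqref{eq:Bo} and \eqref{eq:close} give
\begin{equation}\label{eq:contrib}
e^{-\lambda_is}\leq\sup_X|\sigma_i|^2e^{-ku_s}\leq C_ke^{Cs}\sup_X|\sigma_i|^2e^{-kw_s}.
\end{equation}
Second, let $\Sigma(\xi)$ be the difference between the largest and the smallest of the numbers $\lambda_i+\alpha_i(\xi)$. By \eqref{eq:seq}, \eqref{eq:close} and \eqref{eq:star},
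\begin{equation}\label{eq:spread}
c\ell\leq\osc(\ell\xi\star w_\ell)+C\ell/k+C_k\leq\ell\,\Sigma(\xi)/k+C\ell/k+C_k.
\end{equation}

Now let $j\to\infty$. By a diagonal argument we can assume that for every $k$ the $\sigma_i$ and $\lambda_i$ converge, with $\alpha_i$ independent of $j$. Replace the limiting $\lambda_i$ by rational numbers within distance $1$, which changes the ray by at most $s/k$. Then \eqref{eq:close} gives (1), the outer inequality in \eqref{eq:contrib} holds for $w^k_s$ and all $s\geq 0$, and \eqref{eq:spread} gives $\Sigma(\xi)\geq ck-C$.

To obtain (2) it is enough to see that $\lambda_i\leq\chi_{f_k}(\sigma_i)\leq\lambda_i+C$. The first inequality is immediate. If $\lambda=\chi_{f_k}(\sigma_i)$, then adding the term $\lambda-v(\sigma_i)$ to the maximum in \eqref{eq:FS} does not change $f_k$. By (C), the function $e^{\lambda s}|\sigma_i|^2e^{-kw^k_s}$ is then bounded independently of $s$, and \eqref{eq:contrib} implies $\lambda\leq\lambda_i+C$.
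\end{proof}

\begin{lem}\label{lem:limit}
The $f_k$ converge uniformly to a function $f$, with $\|f_k-f\|_\infty\leq C/k$, and we have $\|\chi_f\|_T>0$.
\end{lem}
\begin{proof}
Proposition~\ref{prop:rays}(1) and (C) give $\|f_k-f_l\|_\infty\leq C/k+C/l$, which proves the first claim.

Fix $\xi$ and a large $k$. Let $\sigma=\sigma_i$ be one of the basis vectors, and put $x=k^{-1}(\chi_{f_k}(\sigma)+\alpha_i(\xi))$. By (B), the filtration $\chi_{f_k}$ is a minimum over finitely many valuations, each of which is $O(l)$ on $R_l\setminus\{0\}$. It follows that for all eigenvectors $\tau\in R_l$ we have
\[ |(\chi_{f_k}+\xi)(\sigma^p\tau)-pkx|\leq C'l, \]
with $C'$ depending only on $k$ and $\xi$. Take $l=\lfloor\epsilon p\rfloor$ for a small fixed $\epsilon$, and let $p\to\infty$. The dimension of $\sigma^pR_l$ is a definite fraction of that of $R_{pk+l}$. So a definite fraction of the weights of $\chi_f+\xi$ in degree $pk+l$, divided by the degree, lie within $C/k+C''\epsilon$ of $x$. If $k$ is large and then $\epsilon$ is small, Proposition~\ref{prop:rays}(2) shows that the limiting distribution is not a point mass. Hence $\|\chi_f+\xi\|>0$ for every $\xi$.
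\end{proof}

\section{Controlling the entropy}\label{sec:entropy}
We have no information about $H(f_k)$. In this section we replace $f_k$ by a nearby element of $\sH$ whose entropy can be estimated.

\subsection{Fujita approximations}
Li~\cite{Li23} conjectured, and Trusiani~\cite{Tr} proved, that a big divisor has Fujita approximations along which the contribution of the relative canonical divisor tends to zero. To retain uniform convergence we need this for the particular approximations given by multiplier ideals, so we include a proof.

Let $Z$ be a projective manifold of dimension $d$, and let $D$ be a big $\mathbf{Q}$-divisor. For sufficiently divisible $m$, let $\mathfrak{b}_m$ be the base ideal of $|mD|$, and $\mathscr{J}_m$ the asymptotic multiplier ideal. By \cite[Chapter 11]{Laz} we have $\mathfrak{b}_m\subset\mathscr{J}_m$ and $\mathscr{J}_{qm}\subset\mathscr{J}_m^q$, and if $B$ is a large multiple of a given ample divisor, then $\mathcal{O}(mD+B)\otimes\mathscr{J}_m$ is globally generated for all $m$. Let $Y\to Z$ be a log resolution of $\mathscr{J}_m$, with $\mathscr{J}_m\mathcal{O}_Y=\mathcal{O}(-F_m)$. Then
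\[ P_m=mD+B-F_m \]
is base point free on $Y$.

\begin{lem}\label{lem:fujita}
We have $F_m\cdot P_m^{d-1}=o(m^d)$ and $K_{Y/Z}\cdot P_m^{d-1}=o(m^{d-1})$.
\end{lem}
\begin{proof}
Let $pQ_p$ be the moving part of $|pD|$, on a resolution of $\mathfrak{b}_p$. As $p$ becomes more divisible, $Q_p^d\to\vol(D)$, and for ample $B'$ the numbers $Q_p^{d-1}\cdot B'$ converge to the positive product $\langle D^{d-1}\rangle\cdot B'$. By Boucksom-Favre-Jonsson~\cite{BFJ},
\[ \vol(D+\epsilon B')=\vol(D)+d\epsilon\,\langle D^{d-1}\rangle\cdot B'+o(\epsilon). \]
If $p=qm$, then $\mathfrak{b}_p\subset\mathscr{J}_m^q$, so $mD-F_m-mQ_p$ is effective. Suppose that $r\geq1$ and an ample $B'$ are fixed, and that $N=r(mD-F_m)+B'$ is nef. Then $N^d\geq(rmQ_p+B')^d$. Keeping the first two terms of the binomial expansion, and passing to the limit in $p$, we obtain
\begin{equation}\label{eq:gap}
\begin{aligned}
N^d&\geq(rm)^d\vol(D)+d(rm)^{d-1}\langle D^{d-1}\rangle\cdot B'\\
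&=\vol(rmD+B')-o(m^{d-1}).
\end{aligned}
\end{equation}
For $r=1$ and $B'=B$ this shows that $P_m$ is big. Moreover, the orthogonality estimate \cite[Theorem 11.4.21]{Laz} gives
\[ (F_m\cdot P_m^{d-1})^2\leq Cm^d\big(\vol(mD+B)-P_m^d\big), \]
and the first claim follows.

For the second, fix an ample $B_1$ such that $K_Z+B_1$ is very ample. Put
\[ N=(d+1)P_m+K_Z+B_1,\qquad\text{so that}\quad N+K_{Y/Z}=K_Y+B_1+(d+1)P_m. \]
Let $g:Y\to W$ be the generically finite morphism given by $|P_m|$. By the Kawamata-Viehweg theorem, the higher direct images of $\mathcal{O}(K_Y+B_1)$ under $g$ vanish, and
\[ H^i\big(W,g_*\mathcal{O}(K_Y+B_1)\otimes\mathcal{O}_W(d+1-i)\big)=0\quad\text{for }i>0. \]
By Castelnuovo-Mumford regularity, $g_*\mathcal{O}(N+K_{Y/Z})$ is globally generated. So $|N+K_{Y/Z}|$ has no base points over the open set where $g$ is finite, whose complement in $W$ has codimension at least two.

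On a resolution of this linear system, write $N+K_{Y/Z}=N'+\Gamma$, with $N'$ free and $\Gamma$ the fixed part. We have just seen that $\Gamma\cdot P_m^{d-1}=0$. Since $N$ is free, $N'-N=K_{Y/Z}-\Gamma$ is effective. As $P_m$, $N-P_m$ and $N'$ are nef, it follows that
\[ K_{Y/Z}\cdot P_m^{d-1}=(N'-N)\cdot P_m^{d-1}\leq(N'-N)\cdot N^{d-1}\leq(N')^d-N^d. \]
Let $r=d+1$ and $B'=rB+K_Z+B_1$. Adding an effective exceptional divisor to a pullback does not change its volume, so
\[ (N')^d\leq\vol(rmD+B'+K_{Y/Z})=\vol(rmD+B'). \]
Comparing this with \eqref{eq:gap} completes the proof.
\end{proof}

\subsection{A better approximation}
Roughly speaking, we now replace $f_k$ by the envelope of $f_k+\delta A$. The use of such perturbations to bound the entropy is related to the approaches of \cite{BBJ, DZ}.

\begin{prop}\label{prop:better}
Let $\psi'\in\sH$ be invariant, and let $\delta>0$ be rational. There is an invariant $\psi\in\sH$ such that
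\[ \psi'-\delta^2\leq\psi\leq\psi'+\delta A+\delta^2,\qquad\delta H(\psi)\leq E(\psi)-E(\psi')+\delta^2. \]
\end{prop}
\begin{proof}
Write $\psi'=f_{D'}$ on a $T^{\mathbf C}$-equivariant model $\cX$. After adding a constant to $\psi'$, we can assume that $L+D'$ is semiample and big on $\cX$. We apply Lemma~\ref{lem:fujita} to
\[ Z=\cX,\qquad D=L+D'+\delta K_\cX^{\log},\qquad B=r(L+D_0), \]
where $D_0$ is a $\mathbf{Q}$-divisor supported in $\cX_0$ such that $L+D_0$ is ample, and $r$ is a large integer. Since $m(L+D')$ is free and $\mathfrak{b}_m\subset\mathscr{J}_m$, we have
\[ 0\leq F_m\leq m\delta K_\cX^{\log}. \]
In particular $\mathscr{J}_m$ is trivial away from $\cX_0$. It is also invariant, so we can take $Y$ to be an equivariant model. Then $P_m=(m+r)\cL_m$, where
\[ \cL_m=L+D_m,\qquad D_m=\frac{m(D'+\delta K_\cX^{\log})+rD_0-F_m}{m+r}, \]
and $\psi=f_{D_m}$ is an invariant element of $\sH$. The bounds on $F_m$ give
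\[ \psi'-O(1/m)\leq\psi\leq\psi'+\delta A+O(1/m). \]

Since $Y_{0,\mathrm{red}}$ is at most the pullback of $\cX_{0,\mathrm{red}}$, we have $K_Y^{\log}\leq K_\cX^{\log}+K_{Y/\cX}$. The second part of Lemma~\ref{lem:fujita} therefore gives
\[ VH(\psi)\leq K_\cX^{\log}\cdot\cL_m^n+o(1). \]
At the same time
\[ \delta K_\cX^{\log}=(D_m-D')+\frac{F_m}{m+r}+\frac{r}{m+r}\big(D'+\delta K_\cX^{\log}-D_0\big). \]
We intersect this with $\cL_m^n$. The first term contributes at most $V(E(\psi)-E(\psi'))$, by (A). The second contributes $o(1)$, by the first part of Lemma~\ref{lem:fujita}. The third contributes $O(1/m)$, since $\MA(\psi)$ is a probability measure. It remains to take $m$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Let $\delta>0$ be small and rational, and choose $k\geq\delta^{-2}$. Apply Proposition~\ref{prop:better} to $\psi'=f_k$, and call the result $\psi_\delta$. Let $f$ be as in Lemma~\ref{lem:limit}.

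We first show that $\psi_\delta\to f$ uniformly as $\delta\to0$. We have $\psi_\delta\geq f-C\delta^2$. For any fixed $l$ we also have $\psi_\delta\leq f_l+C/l+C\delta^2+\delta A$. By (B), the function $A$ can be replaced here by its maximum on the finite support of $\MA(f_l)$. Hence
\[ \limsup_{\delta\to0}\,\sup(\psi_\delta-f)\leq C/l, \]
and $l$ is arbitrary.

Next we estimate the entropy. Let $v_s$ be a ray attached to $\psi_\delta$. Given $s$, Proposition~\ref{prop:rays} allows us to choose $j$ so that $u=u^j_s$ satisfies
\[ \|u-w^k_s\|_\infty\leq C\delta^2s+C_k. \]
By concavity of $\cE$ and Jensen's inequality,
\[ \cE(v_s)-\cE(u)\leq\int(v_s-u)\,\MA(u)\leq\delta\,\Ent(u)+\delta\log\int e^{(v_s-u)/\delta}\,d\mu. \]
By \eqref{eq:Mneg} we have $\Ent(u)\leq-\cG(u)$. After making this substitution, both sides are Lipschitz in $u$ for the supremum norm, with constants independent of $\delta\leq 1$. We may therefore replace $u$ by $w^k_s$, and using (D) we find
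\[ \cE(v_s)-\cE(w^k_s)\leq-\delta\,\cG(w^k_s)+C\delta^2s+O(\log s). \]
Dividing by $s$ and letting $s\to\infty$, we get from (C) that
\[ E(\psi_\delta)-E(f_k)\leq-\delta G(f_k)+C\delta^2. \]
Proposition~\ref{prop:better} now gives $H(\psi_\delta)+G(f_k)\leq C\delta$, and so
\[ M_T(\psi_\delta)\leq C\delta+C\|\psi_\delta-f_k\|_\infty. \]
The right hand side tends to zero with $\delta$, and $\|\chi_f\|_T>0$ by Lemma~\ref{lem:limit}.
\end{proof}

\section{Stability of extremal manifolds}\label{sec:necessity}
It remains to show that (a) implies (b), (c) and (d). In \cite{Sz15}, as in the earlier work of Stoppa and of Stoppa-Sz\'ekelyhidi~\cite{StSz}, strict positivity is obtained by blowing up a well chosen point. We will instead perturb the equation by a well chosen smooth measure.

\subsection{A lower bound for Chow weights}
The following is essentially Donaldson's argument from \cite{Don05}.

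\begin{lem}\label{lem:chow}
Let $\phi$ be a smooth invariant K\"ahler potential, and let $\eta$ be an invariant rational filtration of $R_k$ with weights in $[-\Lambda k,\Lambda k]$. Choose an adapted basis of eigenvectors which is orthonormal for $\int|\sigma|^2e^{-k\phi}\MA(\phi)$. Let $w_s$ be the ray \eqref{eq:FS}, and let $\dot w$ be its derivative at $s=0$. Then $\|w_0-\phi\|_\infty=o(1)$, $|\dot w|\leq\Lambda$, and
\begin{gather*}
\overline\eta=\int\dot w\,\MA(\phi)+O(1/k),\\
\Chow(\eta)+\cov(\eta,\xi_{\ext})\geq-\int\dot w\,\big(S(\omega_\phi)-\underline S-\theta_{\ext}(\phi)\big)\MA(\phi)-O(1/k),
\end{gather*}
where the errors depend only on $\phi$ and $\Lambda$. In addition the average of the numbers $\alpha_i(\xi)/k$ converges to $c_\xi$.
\end{lem}
\begin{proof}
We have $\dot w=k^{-1}\sum\lambda_i|\sigma_i|^2/\sum|\sigma_i|^2$. The Bergman kernel expansion (see \cite{SzBook}) states that in $C^2$
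\[ \rho:=N_k^{-1}\sum|\sigma_i|^2e^{-k\phi}=1+\frac{S(\omega_\phi)-\underline S}{2k}+O(k^{-2}). \]
So $w_0\to\phi$, and $\MA(w_0)=(1+O(k^{-2}))\MA(\phi)$. By orthonormality $\overline\eta=\int\dot w\rho\,\MA(\phi)$. The function $\cE(w_s)$ is convex, with slope $E(\eta)$ at infinity, so $E(\eta)\geq\int\dot w\,\MA(w_0)$. Therefore
\[ \Chow(\eta)\geq-\int\dot w\,(S(\omega_\phi)-\underline S)\,\MA(\phi)-O(1/k). \]

Pulling back by $g_{s\xi}$ shows that
\[ e^{s(\alpha_i(\xi)-kc_\xi)}\int|\sigma_i|^2e^{-k(s\xi\star\phi)}\MA(s\xi\star\phi)=1. \]
Differentiating at $s=0$ gives
\[ \frac{\alpha_i(\xi)}k-c_\xi=\int\theta_\xi(\phi)|\sigma_i|^2e^{-k\phi}\MA(\phi)+O(1/k). \]
Averaging over $i$ proves the last claim. Multiplying by $\lambda_i/k$ before averaging gives $\cov(\eta,\xi)=\int\dot w\,\theta_\xi(\phi)\MA(\phi)+O(1/k)$, which completes the proof.
\end{proof}

Now fix an invariant rational filtration $\chi$ with $\|\chi\|_T>0$. Let $\psi_l=\FS(\chi^{(l)})$ and $e=\lim_l\overline{\chi^{(l)}}$. By multiplicativity we have $\psi_l\leq\psi_{ml}$ and $E(\psi_l)\leq e$. Lemma~\ref{lem:chow} shows that $\Chow(\chi^{(l)})$ is bounded below, and so $E(\psi_l)\to e$. Both $\chi$ and $\chi_{\psi_l}$ dominate the filtration generated by $\chi^{(l)}$, whose normalized average weight tends to $E(\psi_l)$. Comparing the ordered weights in each eigenspace of $T$, we get
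\begin{equation}\label{eq:pairing}
|\langle\chi_{\psi_l},\xi_{\ext}\rangle-\langle\chi,\xi_{\ext}\rangle|\leq C(e-E(\psi_l))\to0.
\end{equation}

\subsection{Perturbing the extremal metric}
Assume (a). After applying an automorphism, we can take our invariant reference metric $\omega$ to be extremal.

Let $U^l_s$ be the largest subgeodesic ray with $U^l_0\leq0$ that is bounded above, up to a constant, by a ray attached to $\psi_l$. It is invariant, it satisfies $|U^l_s|\leq\Lambda s$, and $\cE(U^l_s)=sE(\psi_l)$ (see \cite{BBJ}). The rays $U^{l!}$ increase with $l$. Let $U$ be the upper semicontinuous regularization of their limit. Then $U$ is an invariant subgeodesic ray, so it is convex in $s$. We have $|U_s|\leq\Lambda s$, and $\cE(U_s)=se$ by Bedford-Taylor's convergence theorem. By construction, if $w_s$ is attached to some $\psi\leq\psi_l$, for any $l$, then
\begin{equation}\label{eq:below}
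w_s\leq U_s+\sup w_0 .
\end{equation}

\begin{lem}\label{lem:measure}
There is an $s>0$, and a smooth positive invariant probability measure $\nu$, such that $\int\theta_\xi(0)\,d\nu=0$ for all $\xi\in\ft$, and $\int U_s\,d\nu<se$.
\end{lem}
\begin{proof}
Suppose not, and fix $s$. As $\nu$ varies over all smooth positive invariant probability measures, the functionals $\xi\mapsto\int\theta_\xi(0)\,d\nu$ fill a convex neighborhood of $0\in\ft^*$. The infimum of $\int(s^{-1}U_s-e)\,d\nu$ over those $\nu$ giving a fixed functional is a bounded convex function on this neighborhood, and it is non-negative at $0$. A subgradient at $0$ is an element $\xi_s\in\ft$ such that
\[ s^{-1}U_s\geq e+\theta_{\xi_s}(0). \]
This holds almost everywhere, and hence everywhere by upper semicontinuity. The $\xi_s$ are bounded, since $s^{-1}U_s\leq\Lambda$ and the Hamiltonians have mean zero. Let $\xi$ be a limit point of $\xi_s$ as $s\to0$. Since $s^{-1}U_s$ is increasing in $s$, we get $U_s\geq se+s\theta_\xi(0)$ for all $s$.

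Consider the subgeodesic ray $U'_s=(-s\xi)\star U_s$. Since $s\xi\star0=s\theta_\xi(0)+O(s^2)$, we have $U'_s\geq se-O(s^2)$ for small $s$, and then $U'_s\geq se$ for all $s$ by convexity. But $\cE(U'_s)=se$, so $U'_s=se$. Now apply \eqref{eq:below} and \eqref{eq:star} to the ray defined by $\chi^{(k)}$. We find that
\[ \frac{\lambda_i-\alpha_i(\xi)}k\leq e-c_\xi\quad\text{for all }i. \]
The left hand sides are bounded, and their average converges to $e-c_\xi$. Their variance therefore tends to zero, which contradicts $\|\chi\|_T>0$.
\end{proof}

\begin{proof}[Proof that (a) implies (b), (c) and (d)]
Fix $s$ and $\nu$ as in Lemma~\ref{lem:measure}, and put $\kappa=e-s^{-1}\int U_s\,d\nu>0$. The linearization of $u\mapsto S(\omega_u)-\theta_{\ext}(u)$ at $0$ is minus the Lichnerowicz operator. Since $T$ is maximal, its kernel and cokernel on invariant functions are spanned by the constants and the $\theta_\xi(0)$. By the implicit function theorem, as in LeBrun-Simanca~\cite{LS}, for small $\delta>0$ there is a smooth invariant $\phi$ with $\|\phi\|_{C^4}=O(\delta)$, and a $\zeta\in\ft$, such that
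\[ S(\omega_\phi)-\underline S-\theta_{\ext}(\phi)=\delta\Big(\frac{\nu}{\MA(\phi)}-1\Big)+\theta_\zeta(\phi). \]
No additional constant appears, since both sides have mean zero. The left hand side is orthogonal to all $\theta_\xi(\phi)$, while $\int\theta_\xi(\phi)\,d\nu=O(\delta|\xi|)$. It follows that $\zeta=O(\delta^2)$.

Let $\eta$ be an invariant rational filtration of $R_k$ with weights in $[-\Lambda k,\Lambda k]$, such that $\FS(\eta)\leq\psi_l$ for some $l$. We apply Lemma~\ref{lem:chow} with this $\phi$. By convexity in $s$ and \eqref{eq:below},
\[ \dot w\leq s^{-1}(w_s-w_0)\leq s^{-1}U_s+C\delta+o(1), \]
where $o(1)$ refers to $k\to\infty$ with $\delta$ fixed. Hence
\begin{align*}
\Chow(\eta)+\cov(\eta,\xi_{\ext})&\geq\delta\int\dot w\,\MA(\phi)-\delta\int\dot w\,d\nu-C\delta^2-o(1)\\
&\geq\delta(\overline\eta-e)+\delta\kappa-C\delta^2-o(1).
\end{align*}
Fix $\delta$ so small that $C\delta\leq\kappa/2$. Taking $\eta=\chi^{(k)}$ gives $\Chow_T(\chi)\geq\delta\kappa/2$, which is (c). Taking $\eta=\chi_{\psi_l}^{(k)}$, and letting $k\to\infty$ through sufficiently divisible integers, we get from (B) that
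\[ M_T(\psi_l)\geq\delta(E(\psi_l)-e)+\delta\kappa/2. \]
Letting $l\to\infty$, and using (A) and \eqref{eq:pairing}, we obtain $\Fut_T(\chi)\geq M_T(\chi)\geq\delta\kappa/2$. This proves (b) and (d), and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon, C. T\o nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry III}, Invent. Math. 173 (2008).
\bibitem{AP} C. Arezzo, F. Pacard, \emph{Blowing up and desingularizing constant scalar curvature K\"ahler manifolds}, Acta Math. 196 (2006).
\bibitem{APS} C. Arezzo, F. Pacard, M. Singer, \emph{Extremal metrics on blowups}, Duke Math. J. 157 (2011).
\bibitem{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math. Soc. 30 (2017).
\bibitem{BBJ} R. Berman, S. Boucksom, M. Jonsson, \emph{A variational approach to the Yau-Tian-Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).
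\bibitem{Bo} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. 169 (2009).
\bibitem{BC} S. Boucksom, H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).
\bibitem{BFJ} S. Boucksom, C. Favre, M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
\bibitem{BHJ1} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem{BHJ2} S. Boucksom, T. Hisamoto, M. Jonsson, \emph{Uniform K-stability and asymptotics of energy functionals in K\"ahler geometry}, J. Eur. Math. Soc. 21 (2019).
\bibitem{BJ} S. Boucksom, M. Jonsson, \emph{On the Yau-Tian-Donaldson conjecture for weighted cscK metrics}, preprint (2025).
\bibitem{BJT} S. Boucksom, M. Jonsson, A. Trusiani, \emph{Weighted extremal K\"ahler metrics on resolutions of singularities}, arXiv:2412.06096.
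\bibitem{Cal} E. Calabi, \emph{Extremal K\"ahler metrics}, Seminar on Differential Geometry, Princeton Univ. Press, 1982.
\bibitem{CLS} B. Chen, A.-M. Li, L. Sheng, \emph{Uniform K-stability for extremal metrics on toric varieties}, J. Differential Equations 257 (2014).
\bibitem{CC1} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I): A priori estimates}, J. Amer. Math. Soc. 34 (2021).
\bibitem{CC2} X. Chen, J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II): Existence results}, J. Amer. Math. Soc. 34 (2021).
\bibitem{DLR} T. Darvas, C. H. Lu, Y. Rubinstein, \emph{Quantization in geometric pluripotential theory}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{DZ} T. Darvas, K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).
\bibitem{Der} R. Dervan, \emph{Relative K-stability for K\"ahler manifolds}, Math. Ann. 372 (2018).
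\bibitem{DJL} E. Di Nezza, S. Jubert, A. Lahdili, \emph{Weighted cscK metrics (II): the continuity method}, preprint.
\bibitem{Don02} S. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002).
\bibitem{Don05} S. Donaldson, \emph{Lower bounds on the Calabi functional}, J. Differential Geom. 70 (2005).
\bibitem{GL} V. Guedj, C. H. Lu, \emph{Quasi-plurisubharmonic envelopes 1: uniform estimates on K\"ahler manifolds}, J. Eur. Math. Soc. 27 (2025).
\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge-Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.
\bibitem{Ha} Y. Hashimoto, \emph{Existence of twisted constant scalar curvature K\"ahler metrics with a large twist}, Math. Z. 292 (2019).
\bibitem{He} W. He, \emph{On Calabi's extremal metric and properness}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.
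\bibitem{LS} C. LeBrun, S. Simanca, \emph{Extremal K\"ahler metrics and complex deformation theory}, Geom. Funct. Anal. 4 (1994).
\bibitem{Li22} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).
\bibitem{Li23} C. Li, \emph{K-stability and Fujita approximation}, in Birational geometry, K\"ahler-Einstein metrics and degenerations, Springer, 2023.
\bibitem{Liu} J. Liu, \emph{Disproof of the Yau-Tian-Donaldson conjecture}, preprint (2026).
\bibitem{SS} R. Seyyedali, G. Sz\'ekelyhidi, \emph{Extremal metrics on blowups along submanifolds}, J. Differential Geom. 114 (2020).
\bibitem{StSz} J. Stoppa, G. Sz\'ekelyhidi, \emph{Relative K-stability of extremal metrics}, J. Eur. Math. Soc. 13 (2011).
\bibitem{Sz07} G. Sz\'ekelyhidi, \emph{Extremal metrics and K-stability}, Bull. Lond. Math. Soc. 39 (2007).
\bibitem{SzBook} G. Sz\'ekelyhidi, \emph{An introduction to extremal K\"ahler metrics}, Graduate Studies in Mathematics 152, AMS, 2014.
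\bibitem{Sz15} G. Sz\'ekelyhidi, \emph{Filtrations and test-configurations}, with an appendix by S. Boucksom, Math. Ann. 362 (2015).
\bibitem{Tian} G. Tian, \emph{K\"ahler-Einstein metrics with positive scalar curvature}, Invent. Math. 130 (1997).
\bibitem{To} V. Tosatti, \emph{Regularity of envelopes in K\"ahler classes}, Math. Res. Lett. 25 (2018).
\bibitem{Tr} A. Trusiani, \emph{A solution to the Yau-Tian-Donaldson conjecture through special Fujita approximations}, arXiv:2605.30063.
\end{thebibliography}

\end{document}
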